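\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}\newcommand{\A}{\mathbb A}\newcommand{\PP}{\mathbb P}
\newcommand{\Sn}{\mathbb S_n}\newcommand{\Oh}{\mathcal O}\newcommand{\p}{\mathfrak p}
\newcommand{\cA}{\mathcal A}\newcommand{\cD}{\mathcal D}\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}\newcommand{\cK}{\mathcal K}\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}\newcommand{\cX}{\mathcal X}\newcommand{\cY}{\mathcal Y}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\U}{\mathrm U}\newcommand{\BU}{\mathrm{BU}}
\newcommand{\KK}{\mathrm K}\newcommand{\GW}{\mathrm{GW}}\newcommand{\End}{\mathrm{End}}
\newcommand{\tH}{\widetilde H}\newcommand{\cts}{\mathrm{cts}}\newcommand{\bas}{\mathrm{bas}}
\newcommand{\RG}{R\Gamma}\newcommand{\RHom}{R\mathrm{Hom}}
\newtheorem{theorem}{Theorem}
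\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Cohomologically dense arithmetic subgroups of Morava stabilizer groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be an odd prime, $n\ge12$, and let $A/\F_{p^n}$ be Naumann's abelian variety of dimension $n$. We prove that the unitary quasi-isogenies of $A$ with coefficients in the totally real $p$-adic integers form a dense subgroup of the $n$-th Morava stabilizer group which has the same cohomology, for all finite $p$-torsion coefficients, in degrees at most $\lfloor n/4\rfloor-3$. This discrete group therefore computes the corresponding lines of the Adams--Novikov spectral sequence of the $K(n)$-local sphere. The proof carries homological stability from quasi-split unitary groups to unitary groups of skew-fields, through the basic loci of Shimura varieties.
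\end{abstract}
\maketitle

\section{Introduction}

The homotopy groups of the $K(n)$-local sphere are computed from the continuous cohomology of the Morava stabilizer group $\Sn$ with coefficients in Morava $E$-theory \cite{DH}. For $n=1$ and $p$ odd one can dispense with continuity. If $l$ generates $\mathbb S_1=\Z_p^*$ topologically, then $l^{\Z}$ and $\mathbb S_1$ have the same cohomology with finite $p$-torsion coefficients. This is why the $K(1)$-local sphere is the fibre of $\psi^l-1$.

At greater heights, the role of $l^\Z$ is meant to be played by groups of quasi-isogenies. Behrens \cite{B} used those of a supersingular elliptic curve for $n=2$, and Behrens and Lawson \cite{BL1} built spectra from the unitary quasi-isogenies of abelian varieties for all $n$. The evidence that such groups $\Gamma$ approximate $\Sn$ is density. It was proved in \cite{BL2} for $n=2$, and by Naumann \cite{N} for $n\ge3$; see also \cite[Chapter 15]{BL1}. Density means that the restriction map
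\begin{equation}\label{res}
H^i_{\cts}(\Sn,M)\longrightarrow H^i(\Gamma,M)
\end{equation}
is bijective for $i=0$ and all finite modules $M$, and it implies injectivity for $i=1$. To approximate the sphere one needs larger $i$. Bijectivity for $i=1$ already belongs to the congruence subgroup problem for anisotropic groups of type $A$, for which see \cite{R}. We know of no comparison for these groups in a range of degrees that grows with $n$.

Our main result, Theorem \ref{modular}, is such a comparison. Let $A/\F_{p^n}$ be the abelian variety of \cite[\S5.2]{N}, with a Rosati involution $\dagger$. Let $R$ be the ring of those elements of $\Z_p$ which are totally real algebraic numbers. For odd $p$ we show that the group
\[
\Gamma=\{x\in\End(A)\otimes R\mid x^\dagger x=1\}\subseteq\Sn
\]
makes (\ref{res}) bijective for $i\le\lfloor n/4\rfloor-3$, and injective in the next degree, for every finite module $M$ of $p$-power order. Corollary \ref{sphere} is the consequence for the $K(n)$-local sphere. The passage to an infinite coefficient field is forced: for each $S$-arithmetic subgroup of $\Gamma$, injectivity fails in degree three (Remark \ref{necessary}).

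To recover the whole sphere one would need (\ref{res}) to be bijective in all degrees, and $\Sn$ has dimension $n^2$. We do not prove this, and we do not treat $p=2$.

For $\mathrm{SL}_N$ over number rings, Calegari and Emerton \cite{CE} proved that completed homology stabilizes, and Calegari \cite{C} expressed its stable value through $K$-theory. These methods use subgroups of smaller rank, which the unitary group of a skew-field lacks. We apply them only to the quasi-split unitary group. We then change the group three times, by comparing a Shimura variety with its basic locus:
\[
\text{quasi-split}\ \rightsquigarrow\ \text{definite, over a matrix algebra}\ \rightsquigarrow\
\text{signature $(n-1,1)$, over a skew-field}\ \rightsquigarrow\ \text{definite, over a skew-field}.
\]
Such exchanges of local invariants go back to Cherednik and Drinfeld. The connectivity estimate we need adapts the way Scholze \cite{S1} and Caraiani--Scholze \cite{CS} bound cohomological dimensions by the Hodge--Tate period map. The middle step takes place at $p$ with $p$-torsion coefficients. It rests on work of Mann \cite{M} and Zavyalov \cite{Z}, and on an argument from \cite{S2}.

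Section \ref{arith} introduces the coefficient field and restates the problem in terms of completed homology. Section \ref{qs} treats the quasi-split group. Section \ref{geo} contains the geometry, and section \ref{approx} uses it to prove the arithmetic form of the result, Theorem \ref{main}. The applications are in section \ref{appl}.

\section{Arithmetic}\label{arith}

Throughout, $p$ is an odd prime, $n\ge12$, and
\[
r:=\lfloor n/4\rfloor-3 .
\]
Homology and cohomology have coefficients in $\F_p$ unless others are shown. We fix an imaginary quadratic field $k\subseteq\C$ in which $p=\p\overline\p$ splits, and an odd prime $\ell$ which is inert in $k$.

\subsection{The coefficient field}
Let $F\subseteq\Q_p$ be the field of totally real algebraic numbers lying in $\Q_p$. Then $R=F\cap\Z_p$ is a discrete valuation ring with completion $\Z_p$. The letter $L$ will denote a number field inside $F$. We write $v$ for the place with $L_v=\Q_p$ given by $L\subseteq\Q_p$, and $\Sigma_L$ for the set of real embeddings of $L$.

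By weak approximation and Krasner's lemma, $L$ has extensions inside $F$ with prescribed behaviour at finitely many finite places other than $v$. In particular we can fix a real quadratic field $L_0\subseteq F$ in which $\ell$ is inert. If $L\supseteq L_0$, all places of $L$ above $\ell$ split in $Lk$.

\begin{prop}\label{galois}
Let $\chi$ be the quadratic character of $k/\Q$. For all $i,j\ge0$, the restriction
$H^j(F,(\mu_p\otimes\chi)^{\otimes i})\to H^j(\Q_p,\mu_p^{\otimes i})$ is bijective.
\end{prop}

\begin{proof}
Let $T$ be the field of all totally real numbers. For any prime $q$, every finite extension of $\Q_q$ is generated by a totally real number, again by approximation. Taking $q=p$ shows that the absolute Galois group of $\Q_p$ maps isomorphically onto $\mathrm{Gal}(T/F)$. Taking all $q$ shows that $T$ has $p$-cohomological dimension at most one \cite[II.3.3]{Se}.

The absolute Galois group of $T$ is topologically generated by complex conjugations. So it acts trivially on $\mu_p\otimes\chi$, and $H^1(T,\F_p)=0$ because $p$ is odd. The Hochschild--Serre spectral sequence of $T/F$ now gives the claim.
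\end{proof}

\subsection{Completed homology}
Let $K$ be a compact $p$-adic Lie group. The ring $\Lambda(K):=\F_p[[K]]$ is noetherian \cite{La}. For a dense subgroup $\Delta\subseteq K$ we put
\[
\tH_i(\Delta):=H_i(\Delta,\Lambda(K)).
\]
This is a right $\Lambda(K)$-module, and $\tH_0(\Delta)=\F_p$. By Shapiro's lemma it is unchanged if we intersect $\Delta$ and $K$ with an open subgroup. If $\Delta'\subseteq\Delta$ has closure $K'$, then $\Lambda(K)$ is flat over $\Lambda(K')$, so
\begin{equation}\label{flat}
H_i(\Delta',\Lambda(K))=\tH_i(\Delta')\otimes_{\Lambda(K')}\Lambda(K).
\end{equation}

\begin{prop}\label{criterion}
Suppose $\tH_i(\Delta)=0$ for $0<i\le s$. Then for each finite $K$-module $M$ of $p$-power order, $H^i_{\cts}(K,M)\to H^i(\Delta,M)$ is bijective for $i\le s$ and injective for $i=s+1$.
\end{prop}

\begin{proof}
By the five lemma we may assume $pM=0$. There is a spectral sequence
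$\mathrm{Tor}^{\Lambda(K)}_a(\tH_j(\Delta),M^\vee)\Rightarrow H_{a+j}(\Delta,M^\vee)$.
Its bottom row is the continuous homology of $K$, and its rows $1,\dots,s$ vanish. Now dualize.
\end{proof}

\subsection{Unitary groups}\label{groups}
By a \emph{unitary group} we mean the $\Q$-group $G=\{x\in B\mid x^\dagger x=1\}$. Here $B$ is a central simple $k$-algebra of degree $n$, split away from $p$, and $\dagger$ is an involution of the second kind. We have $G(\Q_p)=B_\p^*$, and $G(\mathbb R)\cong\U(n-b,b)$ for some $0\le b\le n/2$. We call $G$ definite if $b=0$. An order of $B$ stable under $\dagger$ provides an integral model.

Consider pairs $\alpha=(L,S)$ with $L_0\subseteq L\subseteq F$ and $S\supseteq\{p,\ell\}$ a finite set of rational primes. They are ordered by inclusion. Put
\[
\Gamma_\alpha(G):=G(\Oh_L[1/S]),\qquad
H_\alpha:=\prod_{w\mid S,\ w\ne v}G(L_w)\times\prod_{w\nmid S\infty}G(\Oh_{L,w}).
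\]
The group $G$ has weak approximation and finite class numbers, and $G(\Q_p)$ is topologically finitely generated. So for given $L$ and large $S$, the group $\Gamma_\alpha(G)$ is dense in $G(L_v)=G(\Q_p)$, and
\begin{equation}\label{class}
G(\A_{L,f})=G(L)\,H_\alpha K\quad\text{for all compact open }K\subseteq G(\Q_p).
\end{equation}
We use only such $\alpha$, and define
\[
\tH^i_\alpha(G):=\varinjlim_K H^i(\Gamma_\alpha(G)\cap K).
\]

Each $\tau\in\Sigma_L$ maps $\Gamma_\alpha(G)$ to $\U(n-b,b)$, which is homotopy equivalent to $\U(n-b)\times\U(b)$. This defines a bundle $\omega_\tau$ of rank $b$ on the classifying space. The Chern classes of these bundles give a map, natural in $\alpha$,
\begin{equation}\label{chern}
P_L:=H^*(\BU(b)^{\Sigma_L})\longrightarrow\tH^*_\alpha(G).
\end{equation}

An inverse system is pro-zero if each of its terms receives a zero transition map. A pro-isomorphism is a map with pro-zero kernel and cokernel. We call $G$ \emph{$s$-standard} if (\ref{chern}) is a pro-isomorphism in degrees $\le s$.

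\begin{prop}\label{standard}
Fix a compact open subgroup $K\subseteq G(\Q_p)$.

i) $G$ is $s$-standard if and only if $\tH_i(G(F)\cap K)\to\varinjlim_L H_i(\BU(b)^{\Sigma_L})$ is bijective for $i\le s$. For definite $G$ this says that $\tH_i(G(F)\cap K)=0$ for $0<i\le s$.

ii) For definite $G$, this condition depends only on the algebra $B$.
\end{prop}

\begin{proof}
The groups $\Gamma_\alpha(G)\cap K$ are of type $FP_\infty$ \cite{BS}. Hence $\tH_i(\Gamma_\alpha(G)\cap K)$ is a finitely generated $\Lambda(K)$-module, with Pontryagin dual $\tH^i_\alpha(G)$. The colimit of these modules is $\tH_i(G(F)\cap K)$. In a direct system of finitely generated modules with colimit zero, every term is killed by a transition map. Applied to the kernel and cokernel of the dual of (\ref{chern}), this gives i).

Two definite involutions of $B$ are locally isomorphic at infinity, at the primes split in $k$, and at almost all other primes. Choose $L\subseteq F$ so that the places above the remaining primes split in $Lk$. The involutions become isomorphic over $L$ by Landherr's theorem \cite[Chapter 10]{Sl}. So ii) follows from i).
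\end{proof}

\section{The quasi-split case}\label{qs}

\begin{theorem}\label{quasisplit}
The quasi-split unitary group is $r$-standard.
\end{theorem}

This is a unitary analogue of results in \cite{CE,C}, and its proof occupies this section.

The ring $O:=R\otimes\Oh_k$ is a principal ideal domain containing $1/2$. Its two maximal ideals are interchanged by the involution. Let $\epsilon\in\{0,1\}$ be the parity of $n$, and let $\mathbb H$ be the hyperbolic hermitian plane over $O$. For $g\ge0$ put
\[
V_g:=\langle1\rangle^{\epsilon}\oplus\mathbb H^g,\qquad
\Gamma_g:=\U(V_g)\subseteq K_g:=\GL_{2g+\epsilon}(\Z_p).
\]
Then $\Gamma_g$ is dense in $K_g$. The group to be studied is $\Gamma_g$ for $g=\lfloor n/2\rfloor$, and this $g$ satisfies $g\ge2r+6$.

\subsection{Stability}
Write $\tH_i(g):=\tH_i(\Gamma_g)$, and let $\sigma:\tH_i(g-1)\to\tH_i(g)$ be the stabilization map.

\begin{prop}\label{key}
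For $g\ge2$, the group $K_g$ fixes the image of $\sigma$ pointwise.
\end{prop}

\begin{proof}
First, $\tH_*(R)=\F_p$ for the dense subgroup $R\subseteq\Z_p$. Indeed this holds for $\Z$, and $R/\Z$ is uniquely $p$-divisible.

Let $e,f$ be the basis of the last hyperbolic plane. The stabilizer of $e$ is $\Pi=N\rtimes\Gamma_{g-1}$, where $N$ is a central extension of a finite free $R$-module by $R$. By (\ref{flat}) and the Hochschild--Serre spectral sequence, $\tH_*(N)=\F_p$. For the same reason, the projection $\tH_*(\Pi)\to\tH_*(g-1)$ is bijective. Hence the closure of $N$ acts trivially on $\tH_*(\Pi)$. Since $\sigma$ factors through $\tH_*(\Pi)$, this closure fixes the image of $\sigma$. The same is true with $f$ in place of $e$.

The unitary group of the last plane centralizes $\Gamma_{g-1}$, so it also fixes the image, and so does its closure $\GL_2(\Z_p)$. These three closed subgroups generate $K_g$.
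\end{proof}

\begin{prop}\label{stable}
If $g\ge2i+5$, then $\sigma:\tH_i(g-1)\to\tH_i(g)$ is surjective and $K_g$ acts trivially on $\tH_i(g)$. If $g\ge2i+6$, then $\sigma$ is bijective.
\end{prop}

\begin{proof}
Let $W_a$ be the set of isometric embeddings $\mathbb H^{a+1}\to V_g$. Semi-local commutative rings have unitary stable rank one. So the semi-simplicial set $W_\bullet$ is $c$-connected for $c=\lfloor(g-4)/2\rfloor$, and so are its analogues over the rings $O/p^m$; see \cite{MK} and \cite[\S3]{F}. By Witt's theorem, $W_a$ is a single $\Gamma_g$-orbit, with stabilizer $\Gamma_{g-a-1}$.

Put $\overline W_a:=K_{g-a-1}\backslash K_g$. Passing to the limit over $m$ shows that the augmented complex $\F_p[[\overline W_\bullet]]$ is exact in degrees $\le c$. By (\ref{flat}), the action on $W_\bullet$ gives a spectral sequence
\[
E^1_{a,j}=\tH_j(g-a-1)\otimes_{\Lambda(K_{g-a-1})}\Lambda(K_g)\qquad(a\ge-1),
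\]
with $E^\infty_{a,j}=0$ for $a+j\le c$.

The face maps are induced by $\sigma$ and by permutations of hyperbolic planes, and these permutations centralize the stabilizers. Together with Proposition \ref{key}, this shows that the powers of $\sigma$ define a map of complexes in degrees $a\ge0$,
\[
\phi:E^1_{\bullet,j}\longrightarrow\tH_j(g)\otimes\F_p[[\overline W_\bullet]].
\]

We argue by induction on $i$. Let $j<i$, $1\le a\le c$ and $g-a\ge2j+6$. By induction $\phi$ is bijective in degree $a$ and surjective in degree $a+1$. Therefore $E^2_{a,j}=0$.

Suppose $g\ge2i+5$. The vanishing just shown applies whenever $a+j=i$ and $a\ge1$. Hence $E^2_{-1,i}=E^\infty_{-1,i}=0$, so the image of $\sigma$ generates $\tH_i(g)$ as a module. Proposition \ref{key} gives the first assertion.

Suppose $g\ge2i+6$. The vanishing applies whenever $a+j=i+1$ and $a\ge2$, so $E^2_{0,i}=0$. By the first assertion, $E^1_{0,i}=\tH_i(g-1)\otimes\F_p[[\overline W_0]]$. The augmentation $E^1_{0,i}\to\tH_i(g-1)$ has the same composite with both face maps, so it kills $d^1E^1_{1,i}$. If $\sigma x=0$, then $x\otimes1$ is a cycle, hence a boundary, and so $x=0$.
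\end{proof}

\subsection{Hermitian $K$-theory}
From now on $g=\lfloor n/2\rfloor$. Put $\mathcal B:=\mathrm{hocolim}_L\,\BU(g)^{\Sigma_L}$.

\begin{prop}\label{constant}
The map $H_*(\Gamma_g)\to H^{\cts}_*(K_g)\otimes H_*(\mathcal B)$ is bijective in degrees $\le r+1$.
\end{prop}

\begin{proof}
Over $O$ and over $O/p^m$, the unitary groups of $V_g$ and $V_{g+1}$ have the same homology in degrees $<(g-3)/2$ \cite[Theorem B]{F}. Since $r+1<(g-3)/2$, we may let $g$ tend to infinity. By Panin's continuity theorem \cite{P},
\[
H_*(\GL(\Z_p))=\varprojlim_m H_*(\GL(\Z/p^m)).
\]
By the group completion theorem it therefore suffices to show that the map of connective spectra
\begin{equation}\label{gw}
\GW(O)\longrightarrow\KK(\Z_p)\times\varinjlim_L ku^{\Sigma_L}
\end{equation}
is a $p$-adic equivalence. Here $\GW$ is hermitian $K$-theory. On $\pi_0$ the map is an isomorphism after inverting $2$, as the next paragraph shows, so we may then pass to connected covers.

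After inverting $2$, hermitian $K$-theory is the product of $\KK^+$, the part of $K$-theory fixed by duality, and a spectrum whose homotopy groups are the Witt groups \cite{K}. The Witt groups of $O$ are those of $Fk$, because the involution interchanges the two primes. After inverting $2$ they vanish in odd degrees, and in even degrees the signatures identify them with $\varinjlim_L\Z[1/2]^{\Sigma_L}$.

The topological hermitian $K$-theory of $\C$ is $ku\times ku$. Its forgetful map to $ku$ is the sum, and its Witt groups agree with those of the discrete field $\C$ after inverting $2$ \cite{K}. It follows that the square
\[
\begin{array}{ccc}
\GW(O)&\longrightarrow&\varinjlim_L(ku\times ku)^{\Sigma_L}\\
\downarrow&&\downarrow\\
\KK(O)^+&\longrightarrow&\varinjlim_L ku^{\Sigma_L}
\end{array}
\]
is cartesian after inverting $2$. Either projection $ku\times ku\to ku$ identifies the fibre of the sum with $ku$. So it remains to see that
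\[
\KK(O)^+\longrightarrow\KK(\Z_p\times\Z_p)^+=\KK(\Z_p)
\]
is a $p$-adic equivalence.

The residue fields agree, so by localization we may replace the rings by $Fk$ and $\Q_p\times\Q_p$. By the norm residue theorem, the motivic spectral sequence for the mod $p$ $K$-theory of a field of characteristic zero starts from the groups $H^j(-,\mu_p^{\otimes i})$ with $0\le j\le i$. The Adams operation $\psi^{-1}$ acts on these by $(-1)^i$ \cite[VI.4]{W}. On the invariant parts we thus obtain exactly the maps of Proposition \ref{galois}, which are bijective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{quasisplit}]
Let $\Lambda=\Lambda(K_g)$, with augmentation ideal $\mathfrak a$. Let $Q$ be the cone of the map of complexes of $\Lambda$-modules
\[
C_*(\Gamma_g,\Lambda)\longrightarrow C_*(\Gamma_g)\longrightarrow C_*(\mathcal B).
\]
Applying $-\otimes^{\mathbb L}_\Lambda\F_p$ yields the map of Proposition \ref{constant}. So $Q\otimes^{\mathbb L}_\Lambda\F_p$ has no homology in degrees $\le r+1$.

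Suppose $j\le r+1$ is minimal with $H_j(Q)\ne0$. Then $H_j(Q)=H_j(Q)\mathfrak a$. But $H_j(Q)$ is an extension of a submodule of $\tH_{j-1}(g)$ by a quotient of $H_j(\mathcal B)$. By Proposition \ref{stable} it is killed by $\mathfrak a^2$, a contradiction. Hence $\tH_i(g)\to H_i(\mathcal B)$ is bijective for $i\le r$, and Proposition \ref{standard} applies.
\end{proof}

\section{The geometry of some Shimura varieties}\label{geo}

\subsection{Uniformization}\label{unif}
Let $G$ be a unitary group with $b\ge1$, and let $\mathcal H$ be the symmetric space of $G(\mathbb R)$. For neat compact open $\cK\subseteq G(\A_{L,f})$ put
\[
X_\cK:=G(L)\backslash\bigl(\mathcal H^{\Sigma_L}\times G(\A_{L,f})/\cK\bigr).
\]
This is a smooth variety of dimension $d=[L:\Q]\,b(n-b)$. It is open and closed in the PEL Shimura variety of the similitude group with rational multiplier \cite{Ko}. So it carries a polarized abelian scheme, up to isogeny, with an action of $B^{\mathrm{op}}\otimes L$. Up to duality, the $\omega_\tau$ are Morita components of its Lie algebra. For $L\subseteq L'$ the natural map of Shimura varieties is given by $-\otimes_LL'$.

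Let $q\in\{p,\ell\}$. We identify $\C$ with $\C_q$ and regard $X_\cK$ as an adic space. For $L=\Q$, choose an abelian variety $A_0/\overline\F_q$ in the basic locus. Its quasi-endomorphisms commuting with $B^{\mathrm{op}}$ form a central simple $k$-algebra $B'$ of degree $n$. The Rosati involution defines a definite unitary group $I$, with $I(\A_f^q)\cong G(\A_f^q)$. For general $L$ we use the base point $A_0\otimes L$.

We work in one of two situations, always with $L\supseteq L_0$.
\begin{itemize}
\item[(A)] $q=\ell$. Then $B'\cong B$, and $G(L_w)\cong I(L_w)\cong\GL_n(L_w)$ for all $w\mid\ell$.
\item[(B)] $q=p$, $b=1$, and $B$ has invariant $1/n$ at $\p$. Then $B'$ has invariant $1/n\pm1/n$ at $\p$, the sign depending on the identification $\C\cong\C_p$. We choose it so that $B'$ is split. Thus $I(L_w)\cong\GL_n(L_w)$ for all $w\mid p$. The varieties $X_\cK$ are projective.
\end{itemize}
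In both cases all places above $q$ split in $Lk$, so the local data are of EL type.

Let $\cF$ and $\cF'$ be the Hodge--Tate and Grothendieck--Messing flag varieties. Each is a product of Grassmannians $\mathrm{Gr}(b,n)$ indexed by $\Sigma_L$. We group the factors according to the places $w\mid q$, as $\cF=\prod\cF_w$ and $\cF'=\prod\cF'_w$. Put $L_q:=L\otimes\Q_q$. The following collects the known results that we use.

\begin{theorem}\label{known}
i) Fix the level away from $q$, and let $X^*_\cK$ be the minimal compactification. There is a $G(L_q)$-equivariant spectral map $\pi:\varprojlim|X^*_\cK|\to|\cF|$. The space $\cF$ has a basis of quasi-compact opens whose preimages come from affinoid opens at all small levels.

ii) The Rapoport--Zink space $\cM=\prod_w\cM_w$ at infinite level has commuting actions of $G(L_q)$ and $I(L_q)$, and two equivariant period maps. They make it a $G(L_q)$-torsor over an open $\cD=\prod\cD_w\subseteq\cF'$, and an $I(L_q)$-torsor over an open $\cF^{\bas}\subseteq\cF$. Under both maps, tautological bundles pull back to the $\omega_\tau$, up to duality. In case (B), $\cM_v$ is the Drinfeld tower, and it maps onto $\cF_v=\PP^{n-1}$.

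iii) The open subspaces $X^{\bas}_\cK\subseteq X_\cK$ defined by $\pi^{-1}(\cF^{\bas})$ satisfy, compatibly with Hecke operators,
\[
X^{\bas}_\cK\cong I(L)\backslash\bigl(\cM\times G(\A_{L,f}^q)\bigr)/\cK .
\]

iv) Both $\cF$ and $\cF'$ have finite Newton stratifications, whose strata are stable under specialization and generization. The strata are indexed by tuples $(\mathcal E_w)_{w\mid q}$ of vector bundles of rank $n$ on Fargues--Fontaine curves. If $\mathcal E_w$ has slopes $\lambda_{w,1}\ge\dots\ge\lambda_{w,n}$, the stratum has Krull dimension
\[
d-\sum_w\sum_{i<j}(\lambda_{w,i}-\lambda_{w,j}).
\]
The opens $\cF^{\bas}$ and $\cD$ are the strata on which all $\mathcal E_w$ are semistable. The degree of $\mathcal E_w$ is divisible by $n$ on $\cF$ if $I(L_w)\cong\GL_n(L_w)$, and on $\cF'$ if $G(L_w)\cong\GL_n(L_w)$.
\end{theorem}

For i) see \cite[Theorem IV.1.1]{S1} and \cite[Theorem 2.1.3]{CS}. For ii) see \cite[\S\S6--7]{SW}, and for iv) see \cite[\S\S3.5, 4.2]{CS} and \cite[\S5]{CFS}. Part iii) is \cite[Theorems 6.30, 6.36]{RZ}, with two comments. First, a point of bad reduction has slopes $0$ and $1$, so it does not lie over $\cF^{\bas}$. Second, \cite{RZ} treats the similitude group. Our form is obtained by restricting to multiplier one and using the Hasse principle for $G$ and $I$.

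The torsors and the uniformization are defined by moduli problems, and they are compatible with $-\otimes_LL'$.

Suppose $\mathcal E_w$ has degree divisible by $n$ and is not semistable. Twist it to have degree zero, and take a Harder--Narasimhan subbundle of rank $t$ and degree $e\ge1$. Then
\begin{equation}\label{codim}
\sum_{i<j}(\lambda_{w,i}-\lambda_{w,j})\ \ge\ \sum_{i\le t<j}(\lambda_{w,i}-\lambda_{w,j})=ne\ \ge\ n .
\end{equation}

\subsection{Connectivity of the basic locus}
We say that a pair $(Y,U)$ is \emph{acyclic below $m$} if its relative \'etale cohomology vanishes in degrees $<m$. Then $H^i(Y)\to H^i(U)$ is bijective for $i\le m-2$. The property passes to disjoint unions, to simplicial objects, and to quotient stacks by discrete groups.

Put $\cA:=\F_p$ if $q\neq p$, and $\cA:=\Oh^+/p$ if $q=p$. In the second case, vanishing of $\cA$-cohomology will always mean almost vanishing.

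\begin{prop}\label{duality}
Let $X/\C_q$ be a smooth quasi-projective variety of pure dimension $d$, projective if $q=p$. Let $\cS$ be an overconvergent \'etale sheaf of $\F_p$-modules on the associated adic space. If $H^j_c(X,\cS\otimes\cA)$ vanishes for $j>2d-m$, then $\mathrm{Ext}^i(\cS,\F_p)=0$ for $i<m$.
\end{prop}

\begin{proof}
For $q\ne p$ this is Poincar\'e duality \cite[\S7.5]{H}. Let $q=p$. By \cite[Theorem 1.2.7]{M}, tensoring with $\Oh^{+a}/p$ embeds overconvergent sheaves fully faithfully into $\varphi$-modules. So $\RHom(\cS,\F_p)$ is the fibre of an endomorphism of $\RHom(\cS\otimes\Oh^{+a}/p,\Oh^{+a}/p)$. By \cite[Theorem 1.2.8]{M}, the latter complex is
\[
\RHom\bigl(\RG(X,\cS\otimes\cA)^a,\ \Oh^a_{\C_p}/p\bigr)(-d)[-2d].
\]
It lies in degrees $\ge m$, and hence so does the fibre.
\end{proof}

\begin{prop}\label{local}
Let $\Sigma$ be a set of places $w\mid q$ with $G(L_w)\cong\GL_n(L_w)$. Put
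\[
U:=\prod_{w\in\Sigma}\cD_w\times\prod_{w\notin\Sigma}\cF'_w .
\]
For every partially proper \'etale map $e:Y\to\cF'$, the pair $(Y,e^{-1}U)$ is acyclic below $n$.
\end{prop}

\begin{proof}
The relative cohomology is $\mathrm{Ext}^*(\cS,\F_p)$, where $\cS$ is the cokernel of $(e|_{e^{-1}U})_!\F_p\to e_!\F_p$. This sheaf is overconvergent, and it is supported on the complement of $U$. The complement has Krull dimension at most $d-n$, by Theorem \ref{known} iv) and (\ref{codim}). Its residue fields have cohomological dimension at most $d$. By \cite[\S2.8]{H}, $H^j(\cF',\cS\otimes\cA)=0$ for $j>2d-n$. Now apply Proposition \ref{duality}.
\end{proof}

\begin{theorem}\label{global}
In both situations (A) and (B), the pair $(X_\cK,X_\cK^{\bas})$ is acyclic below $n-1$.
\end{theorem}

\begin{proof}
We may pass to a normal open subgroup of $\cK$. So assume $\cK=\cK_q\cK^q$, with $\cK_q$ a uniform pro-$q$ group. Put $\Lambda:=\F_p[[\cK_q]]$. Then $\F_p$ is a perfect $\Lambda$-module: by \cite{La} if $q=p$, and because it is a summand of $\Lambda$ if $q\neq p$.

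Let $Z:=\cF\setminus\cF^{\bas}$. By (\ref{codim}), $\dim Z\le d-n$. Let $Z_\cK\subseteq X^*_\cK$ be the image of $\pi^{-1}(Z)$. Write $\cA_!$ for the extension of $\cA$ by zero to the compactifications. By Proposition \ref{duality} it is enough to show that
\begin{equation}\label{bound}
\RG(Z_\cK,\cA_!)\ \text{ lies in degrees }\le2d-n+1 .
\end{equation}

Let $V\subseteq\cF$ be a quasi-compact open, and let $N\subseteq\cK_q$ be an open normal subgroup stabilizing $V$. Let $V_N\subseteq X^*_{N\cK^q}$ be the open whose preimage at infinite level is $\pi^{-1}(V)$. Define
\[
\cG(V):=R\varprojlim_N\RG(V_N,\cA_!),
\]
the limit being taken along the trace maps. This satisfies the Mayer--Vietoris property, so it defines a bounded below complex of sheaves on the spectral space $|\cF|$.

If $V$ belongs to the basis of Theorem \ref{known} i), then $V_N$ is an affinoid of dimension $d$ for small $N$. Hence $\RG(V_N,\cA_!)$ lies in degrees $\le d$. For $q\ne p$ this is Artin vanishing \cite[Theorem 7.3]{BM}. For $q=p$ it is the bound on $p$-adic nearby cycles in \cite[\S1.4]{Z}, applied to an affine formal model. So the stalks of $\cG$ lie in degrees $\le d+1$.

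The cohomological dimension of a spectral space is at most its Krull dimension \cite{Sd}. Therefore
\[
\RG(Z,\cG)=\varinjlim_{V\supseteq Z}\cG(V)
\]
lies in degrees $\le2d-n+1$. The $\cK_q$-stable $V$ are cofinal in this colimit, and their intersection is $Z$.

For such $V$ we have $\RG(V_N,\cA_!)=\RG(V_{\cK_q},\cA_!\otimes\F_p[\cK_q/N])$. The complex $\F_p[\cK_q/N]\otimes^{\mathbb L}_\Lambda\F_p$ computes $H^{\cts}_*(N)$, so as $N$ shrinks it is pro-isomorphic to $\F_p$. Since $\F_p$ is perfect, tensoring with it commutes with the limit. We obtain
\[
\cG(V)\otimes^{\mathbb L}_\Lambda\F_p=\RG(V_{\cK_q},\cA_!).
\]
In the colimit over $V$ this gives $\RG(Z,\cG)\otimes^{\mathbb L}_\Lambda\F_p=\RG(Z_\cK,\cA_!)$. The derived tensor product preserves upper bounds on degrees, which proves (\ref{bound}).
\end{proof}

\section{Approximation in higher degrees}\label{approx}

Let $G$ and $I$ be as in subsection \ref{unif}. We take $S$ so large that the conditions of subsection \ref{groups} hold for both groups, and that their integral structures correspond outside $S$.

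For compact open $K\subseteq G(\Q_p)$, let $\cX_{\alpha,K}$ be the quotient stack of the tower $\varprojlim X_\cK$ by $H_\alpha K$. It is presented by a simplicial variety whose terms are disjoint unions of varieties $X_\cK$. By (\ref{class}) and the comparison theorems for \'etale cohomology \cite[\S\S3.7--3.8]{H},
\[
H^*(\cX_{\alpha,K})=H^*(\Gamma_\alpha(G)\cap K).
\]
The spaces $X^{\bas}_\cK$ define an open substack $\cX^{\bas}_{\alpha,K}$. Theorem \ref{global}, applied term by term, gives
\begin{equation}\label{lef}
H^i(\Gamma_\alpha(G)\cap K)\cong H^i(\cX^{\bas}_{\alpha,K})\qquad(i\le n-3).
\end{equation}
This isomorphism is natural in $\alpha$ and $K$, and it respects the Chern classes of the $\omega_\tau$.

\subsection{Changing the signature}

\begin{theorem}\label{signature}
In situation (A), and for $s\le n-3$, the group $G$ is $s$-standard if and only if $I$ is.
\end{theorem}

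\begin{proof}
Put $\Delta:=\Gamma_\alpha(I)\cap K$. Since $H_\alpha$ contains $G(L_\ell)$, Theorem \ref{known} and (\ref{class}) for $I$ give
\[
\cX^{\bas}_{\alpha,K}=[\Delta\backslash\cD].
\]
By Proposition \ref{local}, this stack has the cohomology of $[\Delta\backslash\cF']$ in degrees $\le n-2$. The bundles $\omega_\tau$ are defined on $[\Delta\backslash\cF']$. The map $P_L\to H^*(\cF')$ is surjective, and it is bijective in degrees $\le n$.

By the Leray--Hirsch theorem, the natural map $H^*(\Delta)\otimes P_L\to H^*(\cX^{\bas}_{\alpha,K})$ is therefore bijective in degrees $\le n-2$. Using (\ref{lef}) and passing to the colimit over $K$, we find
\[
\tH^*_\alpha(G)\cong\tH^*_\alpha(I)\otimes P_L\quad\text{in degrees}\le n-3,
\]
naturally in $\alpha$ and as $P_L$-modules. So (\ref{chern}) is injective for $G$ in these degrees, with cokernel $\tH^{>0}_\alpha(I)\otimes P_L$. This cokernel is pro-zero in degrees $\le s$ if and only if its direct summand $\tH^{>0}_\alpha(I)$ is.
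\end{proof}

\subsection{Changing the algebra}

\begin{theorem}\label{algebra}
In situation (B), and for $s\le n-3$, if $I$ is $s$-standard then so is $G$.
\end{theorem}

\begin{proof}
Put $\Delta:=\Gamma_\alpha(I)$ and $\cM_{v,K}:=\cM_v/K$. A superscript $v$ will denote the product over the places $w\mid p$ other than $v$. Theorem \ref{known} gives
\[
\cX^{\bas}_{\alpha,K}=[\Delta\backslash(\cM_{v,K}\times\cD^v)]\ \subseteq\
\cY_{\alpha,K}:=[\Delta\backslash(\cM_{v,K}\times\cF'^{\,v})].
\]
This pair is functorial in $\alpha$. When $L$ is enlarged, the new places above $v$ receive their coordinates through the period map $\cM_{v,K}\to\cD_v$.

\emph{Step 1: in degrees $<n$, the relative cohomology of this pair is pro-zero, uniformly in $K$.}
Proposition \ref{local} does not apply directly, because $B$ need not split at the places $w\neq v$. Choose $L'\subseteq F$ of degree $n$ over $L$, in which all these places are inert. Let $\Sigma$ be the set of places of $L'$ above them. Then $G(L'_w)\cong\GL_n(L'_w)$ for $w\in\Sigma$.

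Let $\Sigma'$ consist of the remaining places of $L'$ above $p$, other than its distinguished place. They all lie above $v$, so the corresponding coordinates of the transition map land in $\cD_w$. Hence the transition map to an index $\alpha'=(L',S')$ factors through the quotient by $\Gamma_{\alpha'}(I)$ of the pair
\[
\Bigl(\cM_{v,K}\times\prod_{\Sigma'}\cD_w\times\prod_\Sigma\cF'_w,\ \
\cM_{v,K}\times\prod_{\Sigma'}\cD_w\times\prod_\Sigma\cD_w\Bigr).
\]
This pair is acyclic below $n$ by Proposition \ref{local}, which completes Step 1.

\emph{Step 2: reduction to the place $v$.}
Let $h$ be the first Chern class of the line bundle $\omega_\tau$ belonging to $v$, and put
\[
N^*_\alpha:=\varinjlim_K H^*([\Delta\backslash\cM_{v,K}]).
\]
The stack $\cY_{\alpha,K}$ is an iterated projective bundle over $[\Delta\backslash\cM_{v,K}]$. By the projective bundle formula, $\varinjlim_KH^*(\cY_{\alpha,K})$ equals $N^*_\alpha\otimes_{\F_p[h]}P_L$ in degrees $<2n$. By Step 1 and (\ref{lef}), we obtain a pro-isomorphism
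\[
N^*_\alpha\otimes_{\F_p[h]}P_L\longrightarrow\tH^*_\alpha(G)\quad\text{in degrees}\le n-3 .
\]
The ring $P_L$ is free over $\F_p[h]$. So it remains to show that $\F_p[h]\to N^*_\alpha$ is a pro-isomorphism in degrees $\le s$.

\emph{Step 3: the Hodge--Tate map.}
We follow \cite[\S6]{S2}. Put $J:=I(L_v)\cong\GL_n(\Q_p)$. The $J$-torsor $\cM_v\to\PP^{n-1}$ induces a map
\[
f:[\Delta\backslash\cM_v]\longrightarrow\PP^{n-1},
\]
and $h$ is, up to sign, the pull-back of the hyperplane class.

Because $I$ is definite, $\Delta$ is a cocompact lattice in $\prod_{w\mid S}I(L_w)$. Let it act on the product of the enlarged Bruhat--Tits buildings at the places $w\mid S$, $w\ne v$. This space is contractible, there are finitely many orbits of cells, and the cell stabilizers $\Delta_c$ are cocompact lattices in $J$.

Suppose first that $\Delta$ is torsion-free. Then $[\Delta\backslash\cM_v]$ is a finite homotopy colimit of the spaces $\Delta_c\backslash\cM_v$. Each of these is the inverse limit of the proper rigid spaces $\Delta_c\backslash\cM_{v,K}$, and it maps quasi-compactly to $\PP^{n-1}$ with profinite fibres $\Delta_c\backslash J$. It follows that $N^*_\alpha=H^*([\Delta\backslash\cM_v])$, and that the geometric stalks of $R^jf_*\F_p$ are
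\[
H^j(\Delta,C^\infty(J,\F_p))=\tH^j_\alpha(I).
\]
The last equality is Shapiro's lemma. For general $\Delta$ both statements follow by the Hochschild--Serre spectral sequence of a torsion-free normal subgroup of finite index.

The description of the stalks is natural in $\alpha$. Thus $f_*\F_p=\F_p$, and by hypothesis the sheaves $R^jf_*\F_p$ form pro-zero systems for $0<j\le s$. The Leray spectral sequence shows that $H^i(\PP^{n-1})\to N^i_\alpha$ is a pro-isomorphism for $i\le s$, as required.
\end{proof}

\subsection{Unitary groups of skew-fields}

\begin{theorem}\label{main}
Let $D$ be the central skew-field over $k$ with invariants $1/n$ at $\p$, $-1/n$ at $\overline\p$, and zero elsewhere. Let $G$ be the unitary group of a positive involution of the second kind on $D$. For every compact open subgroup $K\subseteq D_\p^*$, and every finite $K$-module $M$ of $p$-power order, the map
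\[
H^i_{\cts}(K,M)\longrightarrow H^i(G(F)\cap K,M)
\]
is bijective for $i\le r$ and injective for $i=r+1$.
\end{theorem}

\begin{proof}
The quasi-split group is $r$-standard by Theorem \ref{quasisplit}. By Theorem \ref{signature} and Proposition \ref{standard} ii), so is every definite unitary group of the matrix algebra.

Twist the involution of $D$ by a hermitian element with exactly one negative eigenvalue. This gives a unitary group $G'$ with $b=1$. In situation (B) its group $I$ is definite and belongs to the matrix algebra. So $G'$ is $r$-standard by Theorem \ref{algebra}.

In situation (A) the group $I$ of $G'$ is definite and belongs to $D$. By Theorem \ref{signature} and Proposition \ref{standard} ii), $G$ is $r$-standard. The assertion follows from Propositions \ref{standard} i) and \ref{criterion}.
\end{proof}

\begin{remark}
The slope $1/4$ enters only through Theorem \ref{quasisplit}. Any improvement of that theorem, up to degree $n-3$, would give the same improvement of Theorem \ref{main}.
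\end{remark}

\section{Applications}\label{appl}

\subsection{Quasi-isogenies in the Morava stabilizer group}
Let $A/\F_{p^n}$ be simple, with Frobenius a root of $x^2-px+p^n$, and with $\End(A)$ a maximal order. By \cite[\S5.2]{N}, $A$ has dimension $n$, and $\End(A)\otimes\Q$ is a skew-field $D$ as in Theorem \ref{main}. Moreover $\End(A)_\p^*=\Sn$.

Choose any polarization of $A$, with Rosati involution $\dagger$. The involution preserves $\End(A)\otimes\Z_{(p)}$, since $D$ has a unique maximal order at $p$. Put
\[
\Gamma:=\{x\in\End(A)\otimes R\mid x^\dagger x=1\}.
\]

\begin{theorem}\label{modular}
The group $\Gamma$ is dense in $\Sn$. For every finite $\Sn$-module $M$ of $p$-power order,
\[
H^i_{\cts}(\Sn,M)\longrightarrow H^i(\Gamma,M)
\]
is bijective for $i\le\lfloor n/4\rfloor-3$ and injective for $i=\lfloor n/4\rfloor-2$.
\end{theorem}

\begin{proof}
We have $\Gamma=G(F)\cap\Sn$, where $G$ is the unitary group of $(D,\dagger)$. Density is weak approximation, and the rest is Theorem \ref{main}.
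\end{proof}

\begin{remark}\label{necessary}
No single group $\Gamma_\alpha(G)\cap\Sn$ has this property once $r\geq 2$. By \cite{La}, $H^3_{\cts}(\Sn,\Z_p)$ contains a class of infinite order which is inflated from $\Sn/\Z_p^*$. Enlarge $S$ until the $S$-rank exceeds three. The image of $\Gamma_\alpha(G)\cap\Sn$ in the adjoint group then has no rational cohomology in degree three, by the vanishing theorem of Garland and Casselman \cite[Chapter XIII]{BW}. So a non-zero multiple of the class dies on $\Gamma_\alpha(G)\cap\Sn$. The class survives only in the limit over $L$.
\end{remark}

\subsection{The $K(n)$-local sphere}
Let $E$ be Morava $E$-theory over $\F_{p^n}$. The continuous homotopy fixed point spectrum $E^{h\Sn}$ is the unramified extension of degree $n$ of $L_{K(n)}S^0$, and so a wedge of $n$ copies of it \cite{DH}.

The discrete group $\Gamma$ acts on $E$. Its ordinary homotopy fixed point spectrum $E^{h\Gamma}$ is the homotopy limit of the spectra $E^{h(\Gamma_\alpha(G)\cap\Sn)}$. As in \cite{BL1}, the action on a product of buildings exhibits each of these as a finite homotopy limit of spectra $E^{hH}$, with $H$ a finite group of quasi-isogenies.

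\begin{cor}\label{sphere}
Let $X$ be a finite spectrum. The map
\[
E^{h\Sn}\wedge X\longrightarrow E^{h\Gamma}\wedge X
\]
induces an isomorphism on the lines $s\le\lfloor n/4\rfloor-3$ of the $E_2$-terms of the homotopy fixed point spectral sequences. Every homotopy class of the source which is detected on a line $s\le\lfloor n/4\rfloor-2$ has non-zero image.
\end{cor}

\begin{proof}
On $E_2$-terms the map is the restriction $H^s_{\cts}(\Sn,E_tX)\to H^s(\Gamma,E_tX)$. The module $E_tX$ is an inverse limit of finite $\Sn$-modules of $p$-power order. With finite coefficients the cohomology groups on both sides are compact, so no $\varprojlim^1$ terms occur. By Theorem \ref{modular}, the map is bijective for $s\le r$ and injective for $s=r+1$.

By induction on $m\ge2$, the map on $E_m$ is injective for $s\le r+1$ and bijective for $s\le r+2-m$. In particular it is injective on $E_\infty$ for $s\le r+1$, which is the second assertion.
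\end{proof}

\end{document}
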